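# Classifiable C\*-algebras have zero-dimensional diagonals exactly when they have real rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a classifiable C\*-algebra has a C\*-diagonal with totally disconnected spectrum if and only if it has real rank zero. In particular, $\mathcal O_\infty$ and every other unital UCT Kirchberg algebra has a C\*-diagonal with Cantor spectrum. The models are untwisted, come from graphs of rank at most three, and have the least possible dynamic asymptotic dimension.

## 1. Introduction

Call a nonzero C\*-algebra *classifiable* if it is separable, simple, nuclear, $\mathcal Z$-stable and satisfies the UCT. We determine which classifiable algebras come from étale equivalence relations on zero-dimensional spaces, that is, from principal ample groupoids.

### Previous results

Every classifiable algebra has a C\*-diagonal. This is due to X. Li [Li] in the stably finite case and to Evington and Sibbel [ES2, ES3] for Kirchberg algebras; see also [X]. Ivanov and Raad [IR] removed the twist in the stably finite case.

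These constructions use spaces of positive dimension. Li's spectra have dimension three when $K_1$ has torsion. The models in [ES2, ES3] are built from a Deeley–Putnam–Strung space of dimension at least two, because using a Cantor system to remove isotropy typically changes the K-theory.

For Cantor spectrum, the main known results are as follows.

* Putnam [Pu] realised every pair in which $K_0$ is a noncyclic simple dimension group and $K_1$ is torsion-free.
* Ala, Liao and Tikuisis [ALT] realised certain prescribed torsion groups in the zeroth homology. Deeley, Putnam and Strung [DPS] obtained real rank zero algebras with more general torsion by allowing unit spaces of higher dimension.
* Sibbel and Winter [SW] treated $\mathcal O_2$. Evington and Sibbel [ES1] treated $\mathcal O_n$ for $n<\infty$ and an uncountable family of other Kirchberg algebras. See also [BCSS]. The case of $\mathcal O_\infty$ was left open; see the introductions of [KW, ES2].

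### New results

**Theorem A.** For a classifiable C\*-algebra $A$, unital or not, the following are equivalent.

1. $A$ has real rank zero.
2. $A$ has a C\*-diagonal with totally disconnected spectrum.
3. $A\cong C_r^*(\mathcal G)$ for a minimal principal ample groupoid $\mathcal G$.
4. $A$ is stably isomorphic to $C^*(\Gamma)$ for a row-finite 3-graph $\Gamma$ without sources whose path groupoid is principal.

If $K_1(A)$ is torsion-free, a 2-graph suffices in (4).

**Theorem B.** Let $A$ be classifiable with real rank zero. The least dynamic asymptotic dimension of a groupoid as in (3) is

* $0$ if $A$ is AF;
* $1$ if $A$ is not AF and $K_1(A)$ is torsion-free;
* $2$ if $K_1(A)$ has torsion.

**Corollary C.** Every unital UCT Kirchberg algebra has a C\*-diagonal with Cantor spectrum. For $2\le n\le\infty$, the algebra $\mathcal O_n$ comes from a minimal étale equivalence relation on the Cantor set with dynamic asymptotic dimension one.

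### Method

Our towers resemble those of Obermeyer and Winter [OW], who construct a diagonal in $\mathcal Z$ from the *entangled cone* presentation of $Z_{L,L+1}$, due to Rørdam and Winter. Its relations include
$$c_ic_i^*=c_1^2,\qquad \sum_{i=1}^Lc_i^*c_i+s^*s=1,\qquad c_1s=s.$$
The unit is divided into $L$ equal parts and a remainder that fits under one part. This creates arbitrarily tall towers of normalisers without creating K-theory.

If the generators are partial isometries, the relations read $[1]=Lc+b$ with $0\le b\le c$ in $K_0$. We solve an equation of the same form, with an *equivariant multiplicity map* in place of $[1]$ (Lemma 4.2). The edges of a higher-rank Bratteli diagram can then be grouped into towers of heights $L$ and $L+1$, which the factorisation rules rotate. The rotation removes isotropy and bounds the dimension, and it does not affect K-theory.

Several ideas are borrowed:

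* Towers of coprime heights are familiar from Kishimoto's Rokhlin theorems and from approximate divisibility (Blackadar–Kumjian–Rørdam).
* Removing isotropy by auxiliary dynamics appears in [BCSS, SW, ES1].
* Encoding K-groups by an automorphism of a dimension group follows Rørdam [R1].
* Shifting degree by a tensor factor follows Spielberg [Sp].

## 2. Conventions and quoted results

Groupoids are second countable, locally compact, Hausdorff and étale. Following [GWY], $\operatorname{dad}(\mathcal G)\le k$ means the following. For every relatively compact open $E\subset\mathcal G$, there are open sets $U_0,\dots,U_k$ covering $r(E)\cup s(E)$ such that each $E\cap\mathcal G|_{U_i}$ generates a relatively compact subgroupoid.

We write $\mathbb K$ for the compact operators, and $0\in\mathbb N$. We use the following known results.

**(Q1)** [Ku, Re] Diagonals in separable C\*-algebras correspond to twists over principal groupoids. The algebra is simple exactly when the groupoid is minimal. Its tracial states are exactly the integrals of the conditional expectation against invariant probability measures.

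**(Q2)** [R2, R3] Classifiability and real rank zero are invariant under stable isomorphism. Let $A$ be unital and classifiable.

* If $T(A)=\emptyset$, then $A$ is purely infinite and has real rank zero.
* If $T(A)\ne\emptyset$, let $\rho_A:K_0(A)\to\operatorname{Aff}T(A)$ be the pairing. The nonzero positive classes are those with strictly positive image, and every state on $K_0(A)$ comes from a trace. The algebra has real rank zero if and only if $\rho_A$ has dense range [R3, Theorem 7.2]. In that case $T(A)$ is the state space of $K_0(A)$.
* In both cases, nonzero projections in $A\otimes\mathbb K$ with the same $K_0$-class are equivalent.

**(Q3)** Unital classifiable algebras with isomorphic Elliott invariants are isomorphic. This is the Kirchberg–Phillips theorem together with the theorems of Gong–Lin–Niu, Elliott–Gong–Lin–Niu and Tikuisis–White–Winter; see [R2, CGSTW].

**(Q4)** If $\mathcal G$ is principal and ample, then $\dim_{\rm nuc}C_r^*(\mathcal G)\le\operatorname{dad}(\mathcal G)$ [GWY, Theorem 8.6]. A separable, simple, unital, infinite-dimensional algebra of finite nuclear dimension is $\mathcal Z$-stable [Wi]. A separable algebra of nuclear dimension zero is AF.

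**(Q5)** If $\mathcal G$ is principal and ample with $\operatorname{dad}(\mathcal G)\le1$, then $K_1(C_r^*(\mathcal G))\cong H_1(\mathcal G)$, and this group is torsion-free [BDGW, Theorem A and Corollary C].

**(Q6)** [KP] Let $\Gamma$ be a row-finite higher-rank graph without sources. Its path groupoid
$$\mathcal G_\Gamma=\{(x,m-m',y):x,y\in\Gamma^\infty,\ \sigma^mx=\sigma^{m'}y\}$$
is ample, and $C^*(\Gamma)=C_r^*(\mathcal G_\Gamma)$ is nuclear and satisfies the UCT. We write $Z(\lambda)$ for cylinder sets and use the convention $p_v=\sum_{\lambda\in v\Gamma^m}s_\lambda s_\lambda^*$.

If $\widetilde\Gamma$ is the skew product by a functor $\Gamma\to\mathbb Z^k$, then
$$C^*(\widetilde\Gamma)\rtimes\mathbb Z^k\cong C^*(\Gamma)\otimes\mathbb K$$
for the translation action. Here $p_{(v,0)}$ corresponds to $p_v$ tensored with a rank-one projection [KP, §5].

## 3. Real rank zero is necessary

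**Proposition 3.1.** A classifiable algebra $A$ with a diagonal of totally disconnected spectrum has real rank zero.

*Proof.* After cutting by a nonzero projection of the diagonal, we may assume that $A$ is unital with diagonal $C(X)$. By (Q2), we may assume $T(A)\neq\emptyset$, and we must show that $\rho_A$ has dense range.

Evaluations at self-adjoint elements are dense in $\operatorname{Aff}T(A)$. By (Q1), the functions $\mu\mapsto\mu(U)$ with $U$ clopen therefore span a dense subspace. It suffices to approximate $\mu\mapsto\alpha\mu(U)$ for $\alpha\in[0,1]$ and $U\ne\emptyset$.

The groupoid is minimal and $X$ is infinite, so $X$ has no isolated points. Hence every orbit meets $U$ in an infinite set. Given $N$, we can thus find $N$ disjoint clopen subsets of $U$, each carried by a bisection onto the same nonempty clopen set $B$. By minimality and compactness, the rest of $U$ splits into finitely many clopen sets, each carried into $B$ by a bisection.

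Partition $B$ according to the ranges of these bisections. This splits $U$ into clopen towers whose bases partition $B$. Let $V$ consist of $\lfloor\alpha h\rfloor$ levels from each tower of height $h$. Then
$$|\mu(V)-\alpha\mu(U)|\le\mu(B)\le1/N$$
for every invariant probability measure $\mu$. ∎

## 4. Modules and division

Throughout Sections 4–7, $A$ is unital and classifiable with real rank zero, and $G_i=K_i(A)$. The *finite case* is $T(A)\neq\emptyset$, and the *infinite case* is $T(A)=\emptyset$.

Put $R=\mathbb Z[t,t^{-1}]$ and $u=1-t$. Tensor products of groups are over $\mathbb Z$. We use freely that tensor products of injections between torsion-free groups are injective.

An *ordered module* is a countable $R$-module $M$, torsion-free as a group, with an additive map $\rho:M\to\operatorname{Aff}(\Delta)$ such that:

* $\Delta$ is a nonempty Choquet simplex;
* $\rho$ has dense range;
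* $\rho\circ t$ is a positive scalar multiple of $\rho$.

We write $x\succ0$ if $\rho(x)$ is strictly positive.

### 4.1 Encoding a group

Let $G$ be a countable abelian group. Write $G=F/F_0$ with $F$ countable and free abelian. Consider the $\mathbb Z[u]$-module
$$\bigoplus_{i<0}F_0u^i\ \oplus\ \bigoplus_{i\ge0}Fu^i\ \subset F[u,u^{-1}].$$
Multiplication by $u$ is injective with cokernel $G$. The quotient map takes the constant coefficient modulo $F_0$.

Let $\mathcal R(G)$ be the $R$-module obtained by inverting $t=1-u$. It is countable and torsion-free as a group. Localisation is exact and $t$ acts trivially on the cokernel, so
$$0\to\mathcal R(G)\xrightarrow{1-t}\mathcal R(G)\xrightarrow{\ \pi\ }G\to0\tag{1}$$
is exact.

**Lemma 4.1.** There is an ordered module $H$ with an exact sequence
$$0\to H\xrightarrow{1-t}H\xrightarrow{\pi}G_0\to0$$
and the following properties.

(a) In the finite case, $\rho=\rho_A\pi$. In the infinite case, every element of $G_0$ equals $\pi(h)$ for some $h\succ0$.

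(b) For every finite $S\subset H$, $\alpha\in\mathbb R$ and $\delta>0$, there is an $R$-linear map $\gamma:RS\to H$ with $\|\rho(\gamma x)-\alpha\rho(x)\|<\delta$ for all $x\in S$.

*Proof.* In the infinite case take $H=\mathcal R(G_0)\oplus\mathbb Z[1/2]$, with $t=2$ on the second summand. On that summand $1-t$ is invertible, and we let $\pi$ vanish there. Let $\Delta$ be a point and $\rho(x,y)=y$. Then (a) holds. For (b), take $\gamma(x,y)=(0,\alpha'y)$ with $\alpha'$ dyadic and close to $\alpha$.

In the finite case take $H=\mathcal R(G_0)$, $\Delta=T(A)$ and $\rho=\rho_A\pi$. The range is dense by (Q2).

For (b), write each element of $S$ as a power of $t$ times a Laurent polynomial in $u$. Let $F'\subset F$ be generated by the coefficients that occur, and let $G'$ be its image in $G_0$. The group $G'$ is finitely generated, and $\rho_A$ has dense range and kills torsion. By choosing values on a basis of $G'$ modulo torsion, we obtain a homomorphism $\gamma_0:G'\to G_0$ with
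$$\|\rho_A(\gamma_0g)-\alpha\rho_A(g)\|<\delta\qquad(g\in\pi(S)).$$

Lift $\gamma_0$ to a homomorphism $F'\to F$. The lift maps $F'\cap F_0$ into $F_0$. Apply it coefficientwise and invert $t$. This gives an $R$-linear map $\gamma$, defined on a submodule containing $S$, with $\pi\gamma=\gamma_0\pi$. ∎

### 4.2 The module $W$

Let $J=\bigoplus_{i\ge0}\mathbb Z\nu_i$, with $u\nu_0=0$ and $u\nu_i=\nu_{i-1}$ for $i\ge1$. Since $u$ is locally nilpotent, $t=1-u$ is invertible, so $J$ is an $R$-module. For every abelian group $G$,
$$\mathrm{id}\otimes(1-t)\text{ is surjective on }G\otimes J,\text{ with kernel }G\otimes\nu_0\cong G.\tag{2}$$

Fix $k\in\{1,2\}$, where **$k=1$ is allowed only if $G_1$ is torsion-free**. Put
$$H'=\begin{cases}G_1\otimes J&k=1,\\ \mathcal R(G_1)&k=2,\end{cases}\qquad M_1=H\oplus H'.$$
Extend $\rho$ by zero on $H'$. Then $M_1$ is an ordered module.

If $k=1$, put $W=M_1$.

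If $k=2$, define a second ordered module by
$$M_2=R\oplus R\oplus J,\qquad \rho(a,b,\nu)=a(1)+\sqrt2\,b(1)\in\mathbb R.$$
With $\omega=(1,0,0)\in M_2$, put
$$W=(H\otimes R\omega)\oplus(H'\otimes J)\subset M_1\otimes M_2.$$

In both cases $t_i$ denotes $t$ acting on the $i$-th tensor factor, and $t_0=1$. The group $W$ is invariant under each $t_i^{\pm1}$ and is generated by elementary tensors.

### 4.3 Division

Let $S$ be a subset of a submodule $D\subset M_i$. Call a map $f:D\to M_i$ *$S$-positive* if it is $R$-linear and $f(x)\succ0$ for all $x\in S$.

**Lemma 4.2 (division).** Let $D\subset M_1$ be a finitely generated submodule, $S\subset D$ a finite set, $f:D\to M_1$ an $S$-positive map, and $L\ge1$. There are $R$-linear maps $c:D\to H$ and $b:D\to M_1$ such that
$$f=Lc+b,\qquad b\text{ and }c-b\text{ are }S\text{-positive}.$$
In particular, $c$ is $S$-positive and
$$f=L(c-b)+(L+1)b.\tag{3}$$

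*Proof.* Put $\alpha=1/(L+\frac12)$. Apply Lemma 4.1(b) to a finite generating set of $\mathrm{pr}_Hf(D)$ that contains $\mathrm{pr}_Hf(S)$. Set $c=\gamma\,\mathrm{pr}_Hf$ and $b=f-Lc$.

For $x\in S$, both $\rho(bx)$ and $\rho((c-b)x)$ lie within $(L+1)\delta$ of $\frac\alpha2\rho(fx)$. They are therefore strictly positive if $\delta$ is small enough. ∎

**Proposition 4.3.** Let $S_i\subset\{x\in M_i:x\succ0\}$ for $1\le i\le k$, and $Y\subset W$, be finite sets. Let $L\ge2$. Then there are

* submodules $D_i\supset S_i$ with $Y\subset\bigotimes_iD_i$,
* a finite nonempty set $\Theta$,
* for each $\theta\in\Theta$, a group $C_\theta=\prod_{i=1}^k\mathbb Z/\ell_{\theta,i}$ with $\ell_{\theta,i}\in\{L,L+1\}$,
* $S_i$-positive maps $f_{i,\theta}:D_i\to M_i$,

such that
$$\Phi=\sum_{\theta\in\Theta}|C_\theta|\,\bigotimes_{i=1}^kf_{i,\theta}$$
takes values in $W$ and fixes every element of $Y$.

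*Proof.* It suffices to find such a $\Phi$, with $D_1$ finitely generated, that is a nonempty finite sum of tensor products of $S_i$-positive maps. Applying (3) a total of $k$ times to the first factor of each summand then produces the coefficients $|C_\theta|$.

For $k=1$, take the inclusion of the submodule generated by $S_1\cup Y$.

For $k=2$, write each element of $Y$ as a sum of tensors $h\otimes a\omega$ and $h'\otimes\nu$, where $h\in H$, $a\in R$, $h'\in H'$ and $\nu\in J$. Let $D_1$ be generated by $S_1$ and all the $h,h'$ that occur. Let $D_2=M_2$. For $q\ge1$ define
$$\varphi_q:M_2\to R\omega,\qquad\varphi_q(a,b,\nu)=(qa+\lfloor q\sqrt2\rfloor b)\,\omega.$$
Since $\rho(\varphi_qx)/q\to\rho(x)$, we can fix $q$ such that $\varphi_q$ and $\varphi_{q+1}$ are $S_2$-positive.

Lemma 4.2 gives $S_1$-positive maps $g,g':D_1\to H$ with $qg+(q+1)g'=\mathrm{pr}_H$ on $D_1$. Put
$$\Phi=g\otimes\varphi_q+g'\otimes\varphi_{q+1}+\mathrm{pr}_{H'}\otimes\mathrm{pr}_J.$$
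This map takes values in $W$. It fixes each of the tensors $h\otimes a\omega$ and $h'\otimes\nu$ above, so it fixes $Y$.

It remains to absorb the last summand. By Lemma 4.2, $g=2c+b$ with $c$ and $b$ both $S_1$-positive. Then
$$\begin{aligned}g\otimes\varphi_q+\mathrm{pr}_{H'}\otimes\mathrm{pr}_J={}&(c+\mathrm{pr}_{H'})\otimes(\varphi_q+\mathrm{pr}_J)\\&+c\otimes(\varphi_q-\mathrm{pr}_J)+(b-\mathrm{pr}_{H'})\otimes\varphi_q.\end{aligned}$$
Every factor on the right is $S_i$-positive, because $\rho$ vanishes on $H'$ and on $J$. ∎

## 5. The graph

### 5.1 Multiplicity matrices

For a finite nonempty set $I$, call a homomorphism $\mathbb Z^I\to M$ *strict* if it sends every basis vector to an element $\succ0$.

**Lemma 5.1.** Let $M$ be an ordered module, let $x\in M$, and let $g_a:\mathbb Z^I\to M$ be a finite, possibly empty, family of strict maps. There are a strict map $\iota:\mathbb Z^{I'}\to M$ and integer matrices $P_a$ with all entries at least $1$ such that:

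* $\iota P_a=g_a$;
* $\iota$ is injective on $\sum_a\operatorname{im}P_a$;
* $x\in\iota(\mathbb Z^{I'})$, and $x\in\iota(\mathbb N^{I'})$ if $x\succ0$.

*Proof.* With positive cone $\{0\}\cup\{y:y\succ0\}$, the group $M$ is directed, unperforated and simple. It has Riesz interpolation, because $\operatorname{Aff}(\Delta)$ has interpolation for the strict order and $\rho$ has dense range.

By [EHS], $M$ is an inductive limit of simplicial groups. By simplicity, the connecting matrices can be taken to have all entries positive. The maps into $M$ are then strict.

Lift $x$ and the $g_a$ to some stage, lifting positive elements to positive vectors. The sum of the images of the lifted maps is finitely generated. Hence so is the kernel of its map to $M$, and this kernel dies at a later stage. Passing one stage further makes all entries of the lifted matrices positive. ∎

Enumerate, as $(x_{1,n},\dots,x_{k,n})$ for $n\ge0$, all tuples in $\prod_iM_i$ whose tensor product $w_n=\bigotimes_ix_{i,n}$ lies in $W$. We recursively construct strict maps $\iota_{i,n}:\mathbb Z^{I_{i,n}}\to M_i$. Write
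$$I_n=\prod_iI_{i,n},\qquad \iota_n=\bigotimes_i\iota_{i,n}:\mathbb Z^{I_n}\to\bigotimes_iM_i,$$
and identify indices with basis vectors.

Obtain $\iota_{i,0}$ from Lemma 5.1, using $x_{i,0}$ and the empty family. Given stage $n$, apply Proposition 4.3 with
$$S_i=\iota_{i,n}(I_{i,n}),\qquad Y=\{w_n\}\cup\Phi_{n-1}\iota_{n-1}(I_{n-1}),\qquad L=n+2.$$
For $n=0$, take $Y=\{w_0\}$. This gives $\Theta_n$, groups $C_\theta$, maps $f_{i,\theta}$ and $\Phi_n$, and over the whole recursion we get
$$\Phi_nw_n=w_n,\qquad\Phi_{n+1}\Phi_n\iota_n=\Phi_n\iota_n.\tag{4}$$

Next apply Lemma 5.1 to $x_{i,n+1}$ and the strict maps $t^\varepsilon f_{i,\theta}\iota_{i,n}$, for $\theta\in\Theta_n$ and $\varepsilon\in\{0,1\}$. We obtain $\iota_{i,n+1}$ and matrices $P^\varepsilon_{i,\theta}$ with
$$\iota_{i,n+1}P^\varepsilon_{i,\theta}=t^\varepsilon f_{i,\theta}\iota_{i,n}.\tag{5}$$
This completes the recursion.

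For $\theta\in\Theta_n$ and $\eta\in\Theta_{n+1}$ we have
$$P^1_{i,\eta}P^0_{i,\theta}=P^0_{i,\eta}P^1_{i,\theta}.\tag{6}$$
Indeed, by (5) and $R$-linearity, composing either side with $\iota_{i,n+2}$ gives $tf_{i,\eta}f_{i,\theta}\iota_{i,n}$. Both sides take values in a subgroup on which $\iota_{i,n+2}$ is injective.

### 5.2 Labelled 2-graphs

For each $i$, form a graph with vertex set $\bigsqcup_nI_{i,n}$. Vertices in $I_{i,n}$ have *level* $n$. For $\theta\in\Theta_n$ and $\varepsilon\in\{0,1\}$, insert $P^\varepsilon_{i,\theta}(w,v)$ edges of colour $\varepsilon$ and *label* $\theta$, with range $v\in I_{i,n}$ and source $w\in I_{i,n+1}$.

By (6), there is a bijection from paths with colours $(0,1)$ to paths with colours $(1,0)$ that preserves range, source and the ordered pair of labels. Such a bijection defines a 2-graph $\Lambda_i$ [KP, §6].

Exchanging adjacent colours preserves labels. So a morphism with range at level $n$ and source at level $n'$ has a well-defined *label word* $(\theta_n,\dots,\theta_{n'-1})$. Label words concatenate under composition.

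### 5.3 Rotating the towers

For $m=(m_0,\dots,m_k)\in\mathbb Z^{k+1}$, write $\bar m=(m_1,\dots,m_k)$. For any integer vector, $|m|$ denotes the signed sum of its coordinates.

Define a $(k+1)$-graph $\Gamma$ with vertex set $\bigsqcup_nI_n$ as follows. A morphism of degree $m\in\mathbb N^{k+1}$ with range at level $n$ is a triple $(m,(\lambda_i)_{i=1}^k,z)$ such that:

* $\lambda_i\in\Lambda_i$ has range at level $n$ and degree $(|m|-m_i,\,m_i)$;
* all $\lambda_i$ have the same label word $(\theta_j)_{n\le j<n+|m|}$;
* $z=(z_j)_{n\le j<n+|m|}$ with $z_j\in C_{\theta_j}$.

Range and source are taken coordinatewise. Composition is
$$(m,(\lambda_i),z)\,(m',(\lambda_i'),z')=\bigl(m+m',\,(\lambda_i\lambda_i'),\,(z,\ z'-\bar m)\bigr),\tag{7}$$
where $\bar m$ is subtracted from every entry of $z'$.

Composition is associative, since both bracketings of a triple product give the sequence $(z,\,z'-\bar m,\,z''-\bar m-\bar m')$. Given a splitting of the degree, each $\lambda_i$ factors uniquely, all label words split at the same place, and (7) determines the two $z$-sequences. So $\Gamma$ has unique factorisation.

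The matrix counting edges of degree $e_a$ between levels $n$ and $n+1$ is
$$Q_{n,a}=\sum_{\theta\in\Theta_n}|C_\theta|\bigotimes_{i=1}^kP_{i,\theta}^{\delta_{ia}}\qquad(0\le a\le k),$$
where $\delta_{ia}$ is the Kronecker symbol. Its entries are finite and at least $2$, so $\Gamma$ is row-finite without sources. By (5) and Lemma 5.1,
$$\iota_{n+1}Q_{n,a}=t_a\Phi_n\iota_n,\qquad\iota_{n+1}\text{ is injective on }\operatorname{im}Q_{n,a}.\tag{8}$$

## 6. The path groupoid

**Proposition 6.1.** The groupoid $\mathcal G_\Gamma$ is minimal and principal, its unit space has no isolated points, and $\operatorname{dad}(\mathcal G_\Gamma)\le k$.

*Proof.* Any two vertices on different levels are joined by a path, so every orbit meets every cylinder. Every vertex receives at least two edges of degree $e_0$, so no cylinder is a single point.

Write $\operatorname{lev}(x)$ for the level of the range of $x\in\Gamma^\infty$. For $j\ge\operatorname{lev}(x)$, let $\theta_j(x)$ and $z_j(x)$ be the entries with index $j$ in any sufficiently long initial segment of $x$. By (7), these are well-defined and locally constant. For $j\ge\operatorname{lev}(x)+|m|$ we have
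$$\theta_j(\sigma^mx)=\theta_j(x),\qquad z_j(\sigma^mx)=z_j(x)+\bar m.\tag{9}$$

*Principality.* Suppose $\sigma^mx=\sigma^{m'}x$. Comparing levels gives $|m|=|m'|$. By (9), $\bar m-\bar m'$ vanishes in $C_{\theta_j(x)}$ for all large $j$. The cyclic factors of this group have order at least $j+2$. Hence $\bar m=\bar m'$, and so $m=m'$.

*Dimension.* For $N\ge1$ put
$$E_N=\{(x,m-m',y):\sigma^mx=\sigma^{m'}y\text{ has level }N\}.$$
These sets are compact, open and symmetric, and they increase to $\mathcal G_\Gamma$. So it suffices to treat $E=E_N$.

Put $j=8N$. For $(x,g,y)\in E_N$, equation (9) gives
$$\|g\|_\infty\le N,\qquad\theta_j(y)=\theta_j(x),\qquad z_j(y)=z_j(x)+\bar g.\tag{10}$$

For $\theta\in\Theta_j$ and a point of $C_\theta$, let $d_i$ be the distance of its $i$-th coordinate from $0$ in the corresponding cycle. Cover $C_\theta$ by $k+1$ sets. For $k=1$ use
$$\{d_1\le N\},\qquad\{d_1>N\}.$$
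For $k=2$ use
$$\{\max d_i\le3N\},\qquad\{\min d_i\le N,\ \max d_i>3N\},\qquad\{\min d_i>N\}.$$
The cycles have length $8N+2$ or $8N+3$. Hence the preimage in $\mathbb Z^k$ of each set is a union of boxes of $\ell^\infty$-diameter at most $8N+3$, at mutual distance greater than $N$.

Pull these covers back by $x\mapsto(\theta_j(x),z_j(x))$. We obtain clopen sets $U_0,\dots,U_k$ covering $\{x:\operatorname{lev}(x)\le N\}$.

Fix $a$ and consider composable arrows $(x_{l-1},g_l,x_l)\in E_N$ for $1\le l\le p$, with all $x_l\in U_a$. Put $h_l=g_1+\dots+g_l$ and $h_0=0$. Lift $z_j(x_0)$ to $\tilde z\in\mathbb Z^k$. By (10), the points $\tilde z+\bar h_l$ all lie in one box, so $\|\bar h_l\|_\infty\le8N+3$. Also
$$|h_l|=\operatorname{lev}(x_l)-\operatorname{lev}(x_0)\in[-N,N].$$
Therefore $\|h_l\|_\infty\le N':=k(8N+3)+N$.

Let $m^*=(N'+N,\dots,N'+N)$. Every coordinate of $m^*-h_{l-1}$ is at least $N$, so the definition of $E_N$ gives
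$$\sigma^{m^*-h_{l-1}}x_{l-1}=\sigma^{m^*-h_l}x_l.$$
Thus $\sigma^{m^*}x_0=\sigma^{m^*-h_p}x_p$, and this path has level at most $N+|m^*|$. The subgroupoid generated by $E_N\cap\mathcal G_\Gamma|_{U_a}$ therefore lies in the compact set $E_{N+|m^*|}$. ∎

## 7. K-theory

Let $\Sigma\subset K_0(C^*(\Gamma))$ be the set of nonempty finite sums of vertex classes $[p_v]$, with repetitions allowed.

**Proposition 7.1.** There are isomorphisms $K_i(C^*(\Gamma))\cong G_i$ for $i=0,1$. Under them, $\Sigma=G_0$ in the infinite case, and $\Sigma=G_0^+\setminus\{0\}$ in the finite case.

*Proof.* **Step 1: an AF algebra with $K_0=W$.** Let $\widetilde\Gamma$ be the skew product by $\lambda\mapsto\overline{d(\lambda)}\in\mathbb Z^k$. Thus $(\lambda,p)$ has range $(r(\lambda),p)$ and source $(s(\lambda),p+\overline{d(\lambda)})$. Put $B=C^*(\widetilde\Gamma)$.

For $v\in I_n$, give the vertex $(v,p)$ the *height* $(n-|p|,p)\in\mathbb Z^{k+1}$. The degree of a path is the height of its source minus the height of its range.

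For $\beta\in\mathbb Z^{k+1}$ with $|\beta|\ge0$, let $B_\beta$ be the span of the elements $s_\lambda s_\mu^*$ whose common source has height $\beta$. There are finitely many of these. They are matrix units, since paths with the same range and with sources of the same height have the same degree. Thus $B_\beta$ is finite-dimensional and $K_0(B_\beta)=\mathbb Z^{I_{|\beta|}}$.

The Cuntz–Krieger relations give $B_\beta\subset B_{\beta+e_a}$ with multiplicity matrix $Q_{|\beta|,a}$. The directed union of the $B_\beta$ is dense in $B$. So $B$ is AF.

Write $t^p=\prod_it_i^{p_i}$ for $p\in\mathbb Z^k$, and define
$$\psi_\beta=t^{-\bar\beta}\,\Phi_{|\beta|}\,\iota_{|\beta|}:K_0(B_\beta)\to W.$$
By (4) and (8), $\psi_{\beta+e_a}Q_{|\beta|,a}=\psi_\beta$. These maps therefore induce $\psi:K_0(B)\to W$. Under $\psi$, translation by $-e_i$ corresponds to $t_i$.

Suppose $\psi_\beta(\xi)=0$, and put $n=|\beta|$. By (8), $\iota_{n+1}Q_{n,0}\xi=0$, and hence $Q_{n,0}\xi=0$. So $\psi$ is injective.

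The range of $\psi$ contains each $w_n$, since $w_n\in\operatorname{im}\iota_n$ and $\Phi_nw_n=w_n$. These elements generate $W$. So $\psi$ is an isomorphism.

**Step 2: the crossed product.** By (Q6), $K_*(C^*(\Gamma))=K_*(B\rtimes\mathbb Z^k)$. We apply the Pimsner–Voiculescu sequence.

If $k=1$, then $W=H\oplus(G_1\otimes J)$. Lemma 4.1 and (2) give
$$K_0=\operatorname{coker}(1-t)=G_0,\qquad K_1=\ker(1-t)=G_1.$$

If $k=2$, first cross by the second generator. On $H\otimes R\omega$, the map $1-t_2$ is injective with cokernel $H$. On $H'\otimes J$, it is surjective with kernel $H'$. Hence
$$K_0(B\rtimes\mathbb Z)=H,\qquad K_1(B\rtimes\mathbb Z)=H'.$$
By naturality, the remaining generator acts as $t$ on both groups. By Lemma 4.1 and (1), $1-t$ is injective on both, with cokernels $G_0$ and $G_1$. The second Pimsner–Voiculescu sequence gives $K_i(B\rtimes\mathbb Z^2)=G_i$.

Let $\Pi:W\to G_0$ be the map induced by $B\subset B\rtimes\mathbb Z^k$. For $k=1$ it is $\pi\,\mathrm{pr}_H$. For $k=2$ it sends $h\otimes a\omega$ to $a(1)\pi(h)$ and kills $H'\otimes J$. In both cases,
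$$[p_v]=\Pi\Phi_n\iota_n(v)\qquad(v\in I_n).\tag{11}$$

**Step 3: vertex classes.** Let $h\in H$ with $h\succ0$. The tuple $(h)$, respectively $(h,\omega)$, occurs at some place $n$ in our enumeration. By construction, $w_n=\iota_n(\xi)$ for a nonzero $\xi\in\mathbb N^{I_n}$. By (4) and (11),
$$\sum_v\xi_v[p_v]=\Pi(w_n)=\pi(h).$$
Lemma 4.1(a) now gives $\Sigma=G_0$ in the infinite case, and $\Sigma\supset G_0^+\setminus\{0\}$ in the finite case.

In the finite case, $\rho_A\Pi$ is the restriction to $W$ of the map $\bigotimes_ix_i\mapsto\prod_i\rho(x_i)$. So for $v=(v_i)\in I_n$,
$$\rho_A([p_v])=\sum_{\theta\in\Theta_n}|C_\theta|\prod_i\rho\bigl(f_{i,\theta}\iota_{i,n}(v_i)\bigr).$$
This function is strictly positive. Hence $\Sigma\subset G_0^+\setminus\{0\}$. ∎

## 8. Proofs of the main results

Given a nonempty finite or infinite sequence of vertices $(v_l)$, consider the clopen set
$$U=\bigsqcup_lZ(v_l)\times\{l\}\subset\Gamma^\infty\times\mathbb N.$$
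Let $\mathcal G_U$ be the restriction to $U$ of the product of $\mathcal G_\Gamma$ with the full equivalence relation on $\mathbb N$. Its C\*-algebra is the corner of $C^*(\Gamma)\otimes\mathbb K$ cut by the multiplier projection $\sum_lp_{v_l}\otimes e_{ll}$.

The groupoid $\mathcal G_U$ is minimal, principal and ample, and $U$ has no isolated points. Moreover $\operatorname{dad}(\mathcal G_U)\le k$. Indeed, a compact subset involves only finitely many indices $l$, so the covers from Proposition 6.1 can be pulled back.

**Proposition 8.1.** Let $A$ be classifiable with real rank zero. Let $k=2$, or let $k=1$ if $K_1(A)$ is torsion-free. Then $A\cong C_r^*(\mathcal G_U)$ for some $(k+1)$-graph $\Gamma$ and set $U$ as above.

*Proof.* **Unital algebras.** Construct $\Gamma$ from $A$. By Proposition 7.1, choose finitely many vertices with $\sum_l[p_{v_l}]=[1_A]$. Put $C=C_r^*(\mathcal G_U)$.

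The algebra $C$ is unital, simple and infinite-dimensional. It is classifiable by (Q4) and (Q6). As a full corner of $C^*(\Gamma)\otimes\mathbb K$, it satisfies
$$(K_0(C),[1_C],K_1(C))\cong(G_0,[1_A],G_1).$$
By simplicity, every tracial state of $C$ is strictly positive on the classes of nonzero projections, and in particular on $\Sigma$.

In the infinite case $0\in\Sigma$, so $C$ has no tracial state. It is therefore purely infinite, and $C\cong A$ by (Q3).

In the finite case, let $\tau\in T(A)$ and put $g(v)=\tau_*([p_v])>0$. The Cuntz–Krieger relations give
$$g(v)=\sum_{\lambda\in v\Gamma^m}g(s(\lambda)).$$
Hence $\mu(Z(\lambda))=g(s(\lambda))$ defines an invariant Radon measure on $\Gamma^\infty$. The associated trace on $C^*(\Gamma)\otimes\mathbb K$ restricts to a tracial state $\tau'$ on $C$. We have $\tau'_*=\tau_*$, because these agree on the vertex classes, which generate $G_0$.

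It follows that every nonzero element of $K_0(C)^+$ is strictly positive on $T(A)$. Since also $\Sigma\subset K_0(C)^+$, we get $K_0(C)^+=G_0^+$.

By (Q2) and the construction of $\tau'$, the natural map from $T(C)$ to the state space of $G_0$ is surjective. It is injective by (Q1), since the projections of $C(U)$ span a dense subspace of $C(U)$. So it is an affine homeomorphism. The same holds for $A$ by (Q2). Thus the Elliott invariants of $C$ and $A$ agree, and $C\cong A$.

In both cases, every nonzero projection of $C^*(\Gamma)\otimes\mathbb K$ has its class in $\Sigma$. By (Q2), it is equivalent to a finite direct sum of vertex projections.

**Nonunital algebras.** Choose a nonzero projection $q\in A$ and apply the unital case to $qAq$. By Brown's stable isomorphism theorem, $A$ is isomorphic to a hereditary subalgebra of $C^*(\Gamma)\otimes\mathbb K$.

Since $A$ has real rank zero, there are nonzero orthogonal projections $q_1,q_2,\ldots\in A$ whose partial sums form an approximate unit. Each $q_n$ is equivalent to a finite direct sum of vertex projections. Concatenate these lists of vertices to a sequence $(v_l)$.

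Choose partial isometries $y_n$ from $q_n$ to the $n$-th block of $\sum_lp_{v_l}\otimes e_{ll}$. Conjugation by $y_1+\dots+y_n$ gives compatible isomorphisms between increasing sequences of corners. In the limit, $A\cong C_r^*(\mathcal G_U)$. ∎

**Proof of Theorem A.** Propositions 6.1 and 8.1 give (1)⇒(3), (1)⇒(4) and the statement about 2-graphs. The implication (3)⇒(2) is (Q1), and (2)⇒(1) is Proposition 3.1. For (4)⇒(1), apply Proposition 3.1 to $C^*(\Gamma)$ and use invariance under stable isomorphism. ∎

**Proof of Theorem B.** An AF algebra is the algebra of the tail equivalence relation of a Bratteli diagram. This relation is an increasing union of compact open subgroupoids, so it has dimension zero. The other upper bounds follow from Proposition 8.1.

Conversely, a model of dimension zero forces $A$ to be AF by (Q4). A model of dimension at most one forces $K_1(A)$ to be torsion-free by (Q5). ∎

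**Proof of Corollary C.** UCT Kirchberg algebras are classifiable and have real rank zero. In the unital case, $U$ is compact, metrisable, totally disconnected and without isolated points, so it is a Cantor set. Finally, $\mathcal O_n$ is not AF and $K_1(\mathcal O_n)=0$, so Theorem B gives dimension one. ∎
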